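# Rationally connected manifolds carry Hermitian metrics of positive holomorphic sectional curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every rationally connected projective manifold, and so every Fano manifold, admits a Hermitian metric of positive holomorphic sectional curvature. More precisely, a compact Kähler manifold is projective and rationally connected if and only if it admits a Hermitian metric of positive real bisectional curvature. The construction also applies to non-Kähler manifolds. It shows that every finitely presented group is the fundamental group of a compact Hermitian threefold of positive real bisectional curvature.

## 1. Introduction

Let $R$ be the Chern curvature of a Hermitian metric. The metric has *positive holomorphic sectional curvature* (HSC $>0$) if $R(v,\bar v,v,\bar v)>0$ for all $v\ne0$. It has *positive real bisectional curvature* (RBC $>0$) if $\sum R_{i\bar ij\bar j}a_ia_j>0$ for every unitary frame and every nonzero $a\in\mathbb R^n_{\ge0}$. The second condition was introduced by Yang and Zheng. It implies the first, and the two are equivalent for Kähler metrics [YZ].

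Yau conjectured that a compact manifold with a Kähler metric of HSC $>0$ is projective and rationally connected [Yau1, Problem 47]. This was proved by Heier–Wong [HW] for projective manifolds and by Yang [Y1] in general. We consider the converse problem: *does every rationally connected manifold carry a metric with HSC $>0$?* It contains Yau's question of whether the existence of such a metric survives blowing up [Yau2, Problem 67].

The best previous results known to us are the following.

* Kähler metrics with HSC $>0$ were constructed on Hirzebruch surfaces by Hitchin [Hi], and on projectivized bundles over Kähler manifolds with HSC $>0$ by Alvarez–Heier–Zheng [AHZ]. S. Zhang [Zh] constructed them on iterated point blow-ups of projective toric manifolds, hence on all rational surfaces. As he notes, the known examples from these constructions are all rational, and they cover neither blow-ups along curves nor general Fano manifolds.
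* On any rationally connected manifold, Li–Zhang–Zhang [LZZ] found a metric on $T_X$ with positive mean curvature with respect to a second metric. Qing–Sun–Zhou [QSZ] improved this to uniform RC-positivity: at each point there is *some* $u$ with $R(u,\bar u,\cdot,\cdot)>0$. Neither condition gives a sign for $R(v,\bar v,v,\bar v)$.
* Yang and Zheng conjectured that compact manifolds with RBC $>0$ are simply connected and rationally connected. Lin–Ren [LR] disproved this with Hopf surfaces, whose fundamental group is $\mathbb Z$.

We solve the converse problem for Hermitian metrics in all dimensions.

**Theorem A.** *A compact Kähler manifold is projective and rationally connected if and only if it admits a Hermitian metric with RBC $>0$. In particular, every rationally connected projective manifold admits a Hermitian metric with HSC $>0$.*

**Theorem B.** *Let $X$ be a compact complex manifold of dimension at least $3$. If there is a holomorphic map $f:\mathbb P^1\to X$ with $f^*T_X$ ample, then $X$ admits a Hermitian metric with RBC $>0$.*

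**Corollary C.**

1. *Every Fano manifold admits a Hermitian metric with HSC $>0$.*
2. *If a projective manifold $Y$ has a Kähler metric with HSC $>0$, then every projective manifold birational to $Y$ has a Hermitian metric with HSC $>0$. This includes every smooth blow-up of $Y$.*
3. *Every finitely presented group is the fundamental group of a compact Hermitian threefold with RBC $>0$.*

The new part of Theorem A is the existence statement. Our metrics are in general not Kähler, and we make no claim about the existence of Kähler metrics with HSC $>0$.

**Method.** Our method resembles an idea of C. Zhang and X. Zhang [ZZ]: an averaged curvature inequality can be converted into a pointwise one, and the metric used for averaging is free to vary. They apply this to mean curvature, and we treat sectional curvature.

A corrugation in the spirit of Nash [Na] creates curvature on average, and periodic correctors make the gain pointwise. The cost lies in a single cotangent direction, so one large positive eigenvalue of the Hessian of a conformal factor can pay for it (§3). Gauduchon's theorem and a change of metric supply such an eigenvalue outside a neighbourhood of a rational curve (§6). Near the curve we build an explicit model (§§4–5). An embedded very free curve and Gauduchon's theorem are also used in [QSZ].

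## 2. Conventions

Manifolds are connected and metrics are smooth. For a Hermitian form $\alpha$ on $T^{1,0}$ we write $\alpha(v)=\alpha(v,\bar v)$. The complex Hessian of $\varphi$ is denoted $L\varphi$. For $(1,0)$-forms $\ell,\theta$, the expressions $|\ell|^2$ and $2\operatorname{Re}(\ell\bar\theta)$ are Hermitian forms, and $\|\theta\|$ is the pointwise norm.

Put $R_g(u,v)=R(u,\bar u,v,\bar v)$. The letter $A$ denotes a nonzero semipositive tensor $\sum_a v_a\otimes\bar v_a$ at a point. Set
$$\alpha(A)=\sum_a\alpha(v_a),\qquad R_g(A)=\sum_{a,b}R_g(v_a,v_b),\qquad Q_g(A)=\frac{R_g(A)}{g(A)}.$$
Inequalities involving $Q_g$ are meant for all $A$. Thus RBC $>0$ means $Q_g>0$, and
$$Q_{e^{-\varphi}g}=Q_g+L\varphi.\tag{2.1}$$

Let $f(\tau)$ be a holomorphic disc with $f'(0)=u$, and let $s$ be a holomorphic section of $f^*T_X$ with $s(0)=v$. Write $\partial,\bar\partial$ for the derivatives in $\tau$ at $0$. The standard formula
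$$-\partial\bar\partial\, g(s)=R_g(u,v)-|\nabla_us|_g^2\tag{2.2}$$
shows that every such *test section* gives a lower bound for $R_g(u,v)$.

**Lemma 2.1.** *Given $N\ge0$ and $\eta>0$, there are smooth real $1$-periodic functions $B,U,W$, with $B$ supported in $(0,\frac12)+\mathbb Z$, such that*
$$U''=B'^2-1,\qquad W''\ge N\hat B-\eta,\qquad\text{where }\hat B(x)=|B'(x)|+|B'(x+\tfrac12)|.$$

*Proof.* Take $B$ supported, modulo $\mathbb Z$, in an interval of small length $h$, with $\int_0^1B'^2=1$. Then $U$ exists, and $\int_0^1|B'|\le\sqrt h$. The smooth function $\mu=N(B'(x)^2+B'(x+\frac12)^2+h)^{1/2}$ dominates $N\hat B$ and has mean at most $3N\sqrt h$. Solve $W''=\mu-\int_0^1\mu$. ∎

## 3. One positive direction suffices

Call a metric in coordinates *$b$-bounded* if $b^{-1}|dz|^2\le g\le b|dz|^2$ and its coefficients have $C^2$-norm at most $b$.

**Lemma 3.1.** *Let $g$ be $b$-bounded on a ball in $\mathbb C^n$. Let $\sigma,\chi$ be smooth real functions with compact support in the ball, with $0\le\chi\le1$ and $\chi=1$ on $\operatorname{supp}\sigma$. Fix $j$ and $0<\varepsilon<1$, and write $A_i=|dz_i|^2(A)$. There is a metric $g'$, equal to $g$ off $\operatorname{supp}\chi$, with $(1-\varepsilon)g\le g'\le(1+\varepsilon)g$ and*
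$$R_{g'}(A)\ge R_g(A)+\sigma^2\|dz_1\|_g^2A_j^2-\varepsilon g(A)^2-CA_1\,g(A).$$
*The constant $C$ and a $C^2$-bound for $g'$ depend only on $n,b,\sigma,\chi,\varepsilon$.*

*Proof.* Put $x=z_j+\bar z_j$, $\ell=dz_j$ and $\theta=\sigma dz_1$. With $B,U,W$ from Lemma 2.1, define
$$g'=g+k^{-1}B(kx)\,2\operatorname{Re}(\ell\bar\theta)+k^{-2}\Big(U(kx)\|\theta\|_g^2|\ell|^2+W(kx)\chi g\Big).$$
Let $\theta^\sharp$ be the vector $g$-dual to $\theta$, so that $\theta(\theta^\sharp)=|\theta^\sharp|^2=\|\theta\|^2$. Given $u,v$, take the affine test section along the line in direction $u$ for which
$$\nabla^g_us=q:=-B'(kx)\ell(u)\ell(v)\theta^\sharp .$$
We compute the contributions to $-\partial\bar\partial g'(s)$.

The term $g$ contributes $R_g(u,v)-|q|^2$.

For the second term put $E=2\operatorname{Re}(\ell(s)\overline{\theta(s)})$. Its contribution is
$$-kB''|\ell(u)|^2E-2\operatorname{Re}\big(B'\ell(u)\bar\partial E\big)-k^{-1}B\,\partial\bar\partial E,$$
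where
$$\bar\partial E=\ell(v)\overline{\theta(q)+(\nabla_u\theta)(v)}+\overline{\ell(v)}(\nabla_{\bar u}\theta)(v)+\overline{\partial(\ell(s))}\,\theta(v).$$
This contribution is therefore at least
$$2|q|^2-N\chi|B'|\,|\ell(u)||\ell(v)||u||v|-C_k|u|^2|v||dz_1(v)|-O(k^{-1})|u|^2|v|^2.$$
Here $N$ depends only on $n,b,\sigma$, and not on $B$. Use this $N$ in Lemma 2.1.

The last term contributes
$$-U''\|\theta\|^2|\ell(u)\ell(v)|^2-W''\chi|\ell(u)|^2|v|^2+O(k^{-1})|u|^2|v|^2 .$$
To obtain the favourable sign, we take for $W$ in the definition of $g'$ the *negative* of the function given by Lemma 2.1. Thus $-W''\ge N|B'|-\eta$.

Now sum over $(u,v)=(v_a,v_b)$. We have $|q|^2=B'^2\|\theta\|^2|\ell(u)\ell(v)|^2$ and $(\sum_a|\ell(v_a)||v_a|)^2\le A_jg(A)$. Hence
$$R_{g'}(A)\ge R_g(A)+\|\theta\|^2A_j^2-\eta A_jg(A)-O(k^{-1})g(A)^2-C_kA_1^{1/2}g(A)^{3/2}.$$
Choose $\eta$ small and then $k$ large, and apply Young's inequality to the last term. All choices depend only on the stated data. The formula for $g'$ contains no derivatives of $g$, which gives the $C^2$-bound. ∎

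A *$b$-chart at $p$* is a holomorphic chart centred at $p$, with image the unit ball, in which $g$ is $b$-bounded. We say that a pair $(g,\varphi)$ is

* of **type I$(b)$** at $p$ if $Q_g+L\varphi\ge b^{-1}g$ at $p$;
* of **type II$(b,\Lambda)$** at $p$ if $L\varphi\ge\Lambda|dz_1|^2-b|dz|^2$ throughout some $b$-chart at $p$.

**Proposition 3.2.** *For each $n$ and $b\ge1$ there is $\Lambda=\Lambda(n,b)$ with the following property. If a compact complex $n$-fold carries a pair $(g,\varphi)$ that is of type I$(b)$ or II$(b,\Lambda)$ at every point, then it admits a metric with RBC $>0$.*

*Proof.* All constants below depend only on $n$ and $b$. Let $K$ be the set of points not of type I$(b)$, and put $\rho=1/(8b)$. Choose a maximal $\rho/(2\sqrt b)$-separated set $\{p_\nu\}\subset K$, with type II charts $z^\nu$. Write $\mathbb B^\nu_r=\{|z^\nu|<r\}$. The balls $\mathbb B^\nu_{\rho/2}$ cover $K$.

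If $\mathbb B^\nu_\rho$ meets $\mathbb B^\mu_\rho$, comparison of distances gives $\mathbb B^\mu_{2\rho}\subset\mathbb B^\nu_{1/2}$. Cauchy's estimates then bound the derivatives of the transition map on $\mathbb B^\mu_\rho$. Separation of the centres bounds the number of such $\mu$ for each $\nu$. So the balls $\mathbb B^\nu_\rho$ split into a bounded number of families of pairwise disjoint balls.

Let $V=\bigcup\mathbb B^\nu_\rho$. At a point of $V$, let $S(A)$ be the maximum of $|dz_1^\nu|^2(A)$ over the balls containing that point. On $V$ we have $|Q_g|\le C_1g$ and
$$Q_g+L\varphi\ge\Lambda S-C_1g.\tag{3.1}$$

Fix $\sigma,\chi$ supported in $\mathbb B_\rho$, with $\sigma$ equal to a large constant $\Gamma$ on $\mathbb B_{\rho/2}$. Treat the families in turn, applying Lemma 3.1 in each ball for $j=1,\dots,n$. The number of rounds is bounded. After each round the metric has controlled $C^2$-bounds on every $\mathbb B^\nu_\rho$.

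Since $\sum_jA_j^2\ge(\sum_jA_j)^2/n$, the total gain on $K$ is at least $\Gamma^2g(A)^2/(2nb^3)$. Choose $\Gamma$ large and then $\varepsilon$ small. We obtain a metric $g'$, equal to $g$ outside a compact subset of $V$, such that on $V$
$$Q_{g'}\ge Q_g+(C_1+1)\mathbf 1_K\,g-\frac{g}{4b}-C_2S.\tag{3.2}$$

On $K$, (3.1) and (3.2) give $Q_{g'}+L\varphi>0$ if $\Lambda\ge C_2$.

On $V\setminus K$, take a convex combination of the type I inequality and (3.1), with a small weight $w=w(n,b)>0$ on the latter. This gives $Q_g+L\varphi\ge g/(2b)+w\Lambda S$. So $Q_{g'}+L\varphi>0$ there if $\Lambda\ge C_2/w$.

Outside $V$ the type I inequality is unchanged. By (2.1), $e^{-\varphi}g'$ has RBC $>0$. ∎

## 4. A model over the rational curve

Let $m=n-1\ge1$. Let $M$ be the total space of $\bigoplus_{i=1}^m\mathcal O(a_i)$ over $\mathbb P^1$, with all $a_i\ge1$. In the usual coordinates $(z,w)$ put
$$\omega=\frac{|dz|^2}{(1+|z|^2)^2},\qquad r_i=\frac{|w_i|^2}{(1+|z|^2)^{a_i}},\qquad r=\sum r_i,$$
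$$|Dw_i|^2=(1+|z|^2)^{-a_i}\Big|dw_i-\frac{a_iw_i\bar z\,dz}{1+|z|^2}\Big|^2.$$
These are globally defined and $SU(2)$-invariant, and $Lr_i=|Dw_i|^2-a_ir_i\omega$.

For $\kappa\in[0,1]$ put $\rho_i=1+r_i+\kappa r$. Given $p\in M$, rotate the coordinates so that $z(p)=0$. The *standard chart* at $p$ is
$$z,\qquad y_i=\frac{w_i-w_i(p)}{\sqrt{\rho_i(p)}},$$
restricted to a ball of small radius independent of $p$ and $\kappa$. We may shrink this radius finitely many times.

A function or form is *bounded* if, for every $k$, it is $C^k$-bounded in these charts uniformly in $p$ and $\kappa$. For a metric we also require a uniform positive lower bound. These bounds may depend on the $a_i$.

The function $r_j/\rho_j(p)$ is bounded in the chart at $p$. Moreover $\rho_j\le2(1+r)$ and $\kappa\rho_j\le2(1+\kappa r)\le2\rho_i$. It follows that if $h$ is one of $\rho_i$, $1+r$, $1+\kappa r$, then
$$h/h(p)\text{ is bounded and lies in }[\tfrac12,2]\text{ on the standard chart at }p.\tag{4.1}$$
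In particular, $g^\kappa=\omega+\sum|Dw_i|^2/\rho_i$ is a bounded metric.

**Proposition 4.1.** *There is $a_0=a_0(n)$ such that the following holds when all $a_i\ge a_0$. There are a metric $g_M$ on $M$, bounded for $\kappa=0$, and constants $t_i,c_M>0$ with*
$$Q_{g_M}-L\sum t_i\log(1+r_i)\ge c_Mg_M.$$

*Proof.* By continuity it suffices to prove the inequality where all $w_i\neq0$. There put $x_i=a_i^{-1}\log r_i$, and let $\ell_i$ be the $(1,0)$-part of $dx_i$. In the local coordinates $z$ and $\zeta_i=a_i^{-1}\log w_i$,
$$x_i=2\operatorname{Re}\zeta_i-\log(1+|z|^2),\qquad \ell_i=d\zeta_i-\frac{\bar z\,dz}{1+|z|^2},\qquad Lx_i=-\omega.$$
These formulas do not involve the $a_i$.

**Step 1: fibre profiles.** Fix a smooth $G:[0,\infty)\to(0,1/m]$ that has $G'>0$ and $G''<0$ on $[0,3)$ and is constant on $[3,\infty)$. Fix a smooth $\chi:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put $y_0=G'(0)/G(0)$. Choose $c_0\in(0,1]$ such that
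$$y_0^2\ge2c_0,\qquad -(\log G)''/G\ge2c_0\ \text{ on }[0,1],\qquad \chi^2-G''\ge c_0\ \text{ on }[1,\infty).$$

An *$a$-profile* is a smooth function $e^\gamma$ on $\mathbb R$ such that

* $e^\gamma=G$ on $[\frac12,\infty)$;
* $\gamma'>0$ and $K:=-\gamma''e^{-\gamma}\ge c_0$ on $(-\infty,1]$;
* $e^\gamma=c\,e^{ax}/(1+c'e^{ax})$ near $-\infty$, for some $c,c'>0$.

We claim that for every $T$ and all sufficiently large $a$ there is an $a$-profile with
$$\int_{-\infty}^1\sqrt{-e^\gamma\gamma''}\,dx>T.\tag{4.2}$$

Take $e^\gamma=G$ on $[0,\infty)$. For $S\ge1$ put $x_S=-(1-e^{-S})/(Sy_0)$, and define $\gamma'=y_0/(1+Sy_0x)$ on $[x_S,0]$. On this interval $-\gamma''=S\gamma'^2$ and $\int\gamma'=1$. Hence $K\ge2c_0$ there, and the interval contributes at least $\sqrt{SG(0)/e}$ to (4.2). Fix $S$ so that this exceeds $2T$.

For $a\ge2y_0e^S=2\gamma'(x_S)$, extend $\gamma'$ continuously to the left as $a/(1+c'e^{ax})$. There $K$ is a constant multiple of $1/(1+c'e^{ax})$, so it is smallest at $x_S$. At that point $K=\gamma'(a-\gamma')e^{-\gamma}\ge y_0^2\ge2c_0$.

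Finally, smooth the two jumps of $\gamma''$ in very short intervals, preserving its integral over each. This proves the claim.

**Step 2: the metric.** Let $G_i=e^{\gamma_i}$ be any $a_i$-profiles, with associated functions $K_i$. Put
$$g_0=\omega+\sum G_i(x_i)|\ell_i|^2.$$
Since $|\ell_i|^2=|Dw_i|^2/(a_i^2r_i)$, this extends to a smooth metric on $M$. *All constants in Steps 2 and 3 are independent of the $a_i$ and of the profiles.*

Fix $\eta>0$ with $2\eta+2m\eta^2\le c_0/(4n)$. For $j=1,\dots,m$ in turn, take $B_j,U_j,W_j$ from Lemma 2.1 with
$$W_j''\ge N_j\hat B_j-\frac{\eta G(1)}4,\qquad N_j=\frac4{G(1)}\sum_{i<j}\sup\hat B_i .$$
Fix smooth $(1,0)$-forms $\theta_0,\theta_1$ on $\mathbb P^1$ with $\|\theta_0\|_\omega^2+\|\theta_1\|_\omega^2=1$. Define
$$\beta_i=\frac{\chi(x_i)}{k}\sum_{\nu=0}^1B_i(kx_i+\tfrac\nu2)\theta_\nu,\qquad V_i=\frac{\chi(x_i)^2}{k^2}\sum_{\nu=0}^1U_i(kx_i+\tfrac\nu2)\|\theta_\nu\|_\omega^2,$$
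$$P_i=2\operatorname{Re}(\ell_i\bar\beta_i)+V_i|\ell_i|^2,\qquad g=g_0+\sum P_i,\qquad \psi_0=k^{-2}\sum\chi(x_i)W_i(kx_i).$$
For large $k$ we have $\frac12g_0\le g\le2g_0$.

**Step 3: curvature.** Work at a point with $z=0$. Write $u_0=dz(u)$ and $u_i=\ell_i(u)$, and measure vectors with $g_0$. Put
$$A_0=\omega(A),\quad A_i=|\ell_i|^2(A),\quad\hat A_i=G_iA_i,\quad |A|=g_0(A)=A_0+\sum\hat A_i .$$
Let $J=\{i:x_i>1\}$. For $i\notin J$ the form $P_i$ vanishes to infinite order at the point.

Write $\partial\beta_i/\partial x_i=d_i\,dz$ and $V_i''=\partial^2V_i/\partial x_i^2$. The two translates of $B_i$ have disjoint supports, so
$$|d_i|^2-V_i''=\chi(x_i)^2+O(k^{-1}),\qquad |d_i|\le\chi(x_i)\hat B_i(kx_i)+O(k^{-1}).\tag{4.3}$$

In the coordinates $(z,\zeta)$ use the line in direction $u$ and the test section $s=v+\tau q$, where
$$q_0=-\sum_{i\in J}\bar d_iu_iv_i,\qquad q_i=0\quad(i\in J),\qquad q_i=-\gamma_i'u_iv_i\quad(i\notin J).$$
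Along the line, $x_i$ changes by $2\operatorname{Re}(u_i\tau)-|u_0\tau|^2+O(|\tau|^4)$, and
$$\ell_i(s)=v_i+q_i\tau-\bar u_0\bar\tau(v_0+q_0\tau)+O(|\tau|^3).$$
Expanding gives $-\partial\bar\partial\,\omega(s)=2|u_0v_0|^2-|q_0|^2$. For $i\notin J$ it gives
$$\begin{aligned}-\partial\bar\partial\big(G_i|\ell_i(s)|^2\big)=G_i\big[&-\gamma_i''|u_iv_i|^2+\gamma_i'|u_0v_i|^2+2\gamma_i'\operatorname{Re}(u_i\bar u_0v_0\bar v_i)\\&-|u_0v_0|^2+2\operatorname{Re}(\bar u_0q_0\bar v_i)\big].\end{aligned}\tag{4.4}$$
After summing over $(u,v)=(v_a,v_b)$, both terms containing $\gamma_i'$ are nonnegative. Indeed, the second becomes $2\gamma_i'|\sum_av_{a,i}\bar v_{a,0}|^2$. The last term of (4.4) contributes $O(|u_0||u||v|^2)$, and it vanishes if $J=\emptyset$.

It remains to estimate
$$D(u,v)=-|q_0|^2-\partial\bar\partial\sum_{i\in J}(G_i|\ell_i|^2+P_i)(s).$$
This expression is Hermitian in each of $u$ and $v$. It involves only components with indices in $\{0\}\cup J$, and its coefficients are bounded by a constant $C_k$. When $u_0=v_0=0$ it equals
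$$D_0(u,v)=\Big|\sum_{i\in J}\bar d_iu_iv_i\Big|^2-\sum_{i\in J}(G''+V_i'')|u_iv_i|^2 .$$
Hence in general $|D-D_0|\le C_k(|u_0||u||v|^2+|u|^2|v_0||v|)$.

By (4.3) and Cauchy–Schwarz,
$$\sum_{a,b}D_0(v_a,v_b)\ge c_0\sum_{i\in J}A_i^2-2\sum_{i<j}|d_i||d_j|A_iA_j-O(k^{-1})|A|^2.$$
We have $\sum_{i\in J}A_i\le|A|/G(1)\le2g(A)/G(1)$ and
$$L\psi_0(A)=\sum\chi(x_j)W_j''(kx_j)A_j+O(k^{-1})|A|.$$
The choice of the $W_j$ therefore gives
$$2\sum_{i<j}|d_i||d_j|A_iA_j\le L\psi_0(A)g(A)+\big(\tfrac\eta2+O(k^{-1})\big)|A|^2.$$

Now fix $k$ large, and use $\sum G_i\le1$. We obtain a constant $C=C(n)>0$ such that
$$\begin{aligned}R_g(A)+L\psi_0(A)g(A)\ge{}& A_0^2+c_0\sum_{i\in J}\hat A_i^2+\sum_{i\notin J}K_i\hat A_i^2\\&-\eta|A|^2-\mathbf 1_{J\neq\emptyset}\,CA_0^{1/2}|A|^{3/2}.\end{aligned}\tag{4.5}$$

**Step 4: the conformal factor.** Put $t=C^2/\eta$. Choose $a_0$ so that (4.2) can be achieved with $T=t/\eta$ for all $a\ge a_0$, and take such profiles. Then there are smooth functions $F_i$, zero near $-\infty$, such that $F_i''$ has compact support in $(-\infty,1)$ and
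$$0\le F_i''\le\eta\sqrt{-G_i\gamma_i''},\qquad F_i'=t\ \text{ on }[1,\infty).$$
Put $\psi=\psi_0-\sum F_i(x_i)$. We have $-L(F_i(x_i))=F_i'\omega-F_i''|\ell_i|^2$, with $F_i'\ge0$.

For $i\notin J$,
$$F_i''A_i\,g(A)\le2\eta\sqrt{K_i}\hat A_i|A|\le\tfrac12K_i\hat A_i^2+2\eta^2|A|^2.$$
If $J\ne\emptyset$, the terms $F_i'\omega$ contribute at least $\frac t2A_0|A|$, and
$$\tfrac t2A_0|A|-CA_0^{1/2}|A|^{3/2}\ge-\eta|A|^2.$$
Thus (4.5) yields
$$R_g(A)+L\psi(A)g(A)\ge A_0^2+\frac{c_0}2\sum\hat A_i^2-(2\eta+2m\eta^2)|A|^2\ge\frac{c_0}{4n}|A|^2.$$

Put $t_i=t/a_i$. The metric $g$ and the function $h=\psi+\sum t_i\log(1+r_i)$ are bounded for $\kappa=0$. Indeed, their ingredients are smooth across $w_i=0$. For large $x_i$, the function $G_i$ is constant, the perturbations are periodic in $x_i$, and $F_i$ is affine of slope $t$. By (2.1), $g_M=e^{-h}g$ has the required property. ∎

## 5. Creating a large eigenvalue

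Fix $a_i\ge a_0$. From now on constants may depend on the $a_i$. They do not depend on the small parameter $\varepsilon>0$ unless we say so. Put
$$\kappa=\varepsilon^{3/\varepsilon},\qquad\lambda=(1+r)^\varepsilon,\qquad\mu=1+\varepsilon^2\lambda,$$
$$\tilde g=(1-\chi(\kappa r))g_M+\chi(\kappa r)g^\kappa.$$
The metric $\tilde g$ is bounded. This follows from (4.1), because where $\kappa r$ is bounded the standard charts for $\kappa$ and for $0$ differ by uniformly bounded rescalings. Define a new pair on $M$ by
$$g=\mu\tilde g,\qquad \varphi=-\sum t_i\log\rho_i-\sum\rho_i^\varepsilon+\log\mu .$$

**Proposition 5.1.** *There are $c_1,c,C>0$ such that the following hold for all small $\varepsilon$ and all $p\in M$.*

1. *In the standard chart at $p$, the metric $g/\mu(p)$ is bounded uniformly in $\varepsilon$ and $p$. The derivatives of positive order of $\varphi/\mu(p)$ have bounds that depend on $\varepsilon$ but not on $p$.*
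2. *If $\varepsilon^2\lambda(p)\le c_1$, then $Q_g+L\varphi\ge cg$ at $p$.*
3. *If $\varepsilon^2\lambda(p)\ge c_1$, then throughout the standard chart at $p$,*
$$L\varphi\ge\mu(p)\big(c\varepsilon^{-1}|dz|^2-C(|dz|^2+|dy|^2)\big).$$

*Proof.* Part 1 follows from (4.1). For the rest we first show that
$$-L\sum\rho_i^\varepsilon\ge\varepsilon(\lambda/m-1)_+\,\omega-C(\varepsilon+\varepsilon^2\lambda)\tilde g.\tag{5.1}$$

Work at $z=0$. Let $v$ be a $g^\kappa$-unit vector and put $v_j=dw_j(v)$, so that $|v_j|^2\le\rho_j$. Fix $i$ and put
$$\xi=(w_i,1,\sqrt\kappa\,w_1,\dots,\sqrt\kappa\,w_m),\qquad \xi'=(v_i,0,\sqrt\kappa\,v_1,\dots,\sqrt\kappa\,v_m).$$
Then $|\xi|^2=\rho_i$. Let $d$ be the distance from $\xi'$ to the line $\mathbb C\xi$. Direct differentiation gives
$$-L\rho_i^\varepsilon(v)=\varepsilon\rho_i^{\varepsilon-1}\Big[\Big(a_ir_i+\kappa\sum a_jr_j\Big)\omega(v)-d^2-\varepsilon\frac{|\langle\xi',\xi\rangle|^2}{\rho_i}\Big].$$

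Put $\sigma=1+\kappa r$. Then $\rho_i=r_i+\sigma$ and $\kappa\sum|v_j|^2\le2m\sigma$. If $r_i\le\sigma$, then $d^2\le|\xi'|^2\le C\sigma$. If $r_i>\sigma$, then $|v_i/w_i|^2\le2$, so $d^2\le|\xi'-(v_i/w_i)\xi|^2\le C\sigma$. In both cases
$$\rho_i^{\varepsilon-1}d^2\le C\sigma^\varepsilon\le C(1+\varepsilon^3\lambda).$$
Also $|\langle\xi',\xi\rangle|\le C\rho_i$ and $\rho_i^\varepsilon\le2\lambda$. This bounds the negative terms as in (5.1).

The coefficient of $\omega$ is at least $\varepsilon\rho_i^{\varepsilon-1}(\rho_i-1)\ge\varepsilon(\rho_i^\varepsilon-1)\ge0$. Since $\max_i\rho_i^\varepsilon\ge\lambda/m$, (5.1) follows.

Suppose now that $\varepsilon^2\lambda(p)\le c_1\le1$. Then $\kappa(1+r(p))\le\varepsilon^{1/\varepsilon}$. Hence $\tilde g=g_M$ near $p$, and the $2$-jet of $\log\rho_i-\log(1+r_i)$ at $p$ tends to zero uniformly as $\varepsilon\to0$. By (2.1), Proposition 4.1 and (5.1),
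$$Q_g+L\varphi\ge(c_M-o(1)-Cc_1)\tilde g .$$
Fix $c_1$ small. Since $\mu(p)\le2$, part 2 follows.

If $\varepsilon^2\lambda(p)\ge c_1$, then $\varepsilon^2\lambda$ is comparable to $\mu(p)$ on the chart. The Hessians of $\log\rho_i$ and $\log\mu$ are bounded, so (5.1) gives part 3. ∎

## 6. The global construction

**Theorem 6.1.** *Let $X$ be a compact complex manifold of dimension $n\ge2$. Suppose that $X$ contains a smooth rational curve $\Sigma$ with normal bundle $\bigoplus\mathcal O(a_i)$, where all $a_i\ge a_0(n)$. Then $X$ admits a Hermitian metric with RBC $>0$.*

*Proof.* We verify the hypothesis of Proposition 3.2. The parameters are chosen in the order $b,\Lambda,\varepsilon,r_*,\delta$.

**Step 1: transplanting the model.** Identify $M$ with the normal bundle of $\Sigma$. Let $\Phi$ be a smooth tubular neighbourhood map, defined near the zero section, that induces the identity on $\Sigma$ and on its normal bundle. Put $\Phi_\delta(z,w)=\Phi(z,\delta w)$.

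Push the pair of §5 forward by $\Phi_\delta$, and take the $(1,1)$-part of the metric. This gives a pair $(g_\delta,\varphi_\delta)$ near the tube $\mathcal T=\Phi(\{r\le r_*\})$.

Near any point of $\Sigma$ there are holomorphic coordinates $(Z,Z')$ on $X$ in which
$$\Phi(z,w)=\big(z+O(|w|),\,w+O(|w|^2)\big).$$
By compactness they can be chosen with uniform bounds for all rotations of $(z,w)$.

Let $p\in M$ with $\Phi_\delta(p)\in\mathcal T$, and put $\nu=\sqrt{1+r(p)}$. Then $\kappa\nu^2\le\rho_i(p)\le2\nu^2$ and $\delta\nu\le\sqrt{\delta^2+r_*}$. Use the standard chart at $p$ on $M$, and on $X$ use the holomorphic coordinates
$$Z,\qquad \frac{Z_i'/\delta-w_i(p)}{\sqrt{\rho_i(p)}}.$$
By Taylor's formula, $\Phi_\delta$ in these coordinates differs from the identity by $O_\varepsilon(\delta\nu)$ in $C^4$. So if $r_*$ and $\delta$ are small in terms of $\varepsilon$, the $C^2$-bounds on the metric and the inequalities of Proposition 5.1 persist for $(g_\delta,\varphi_\delta)$. They hold on charts of half the radius, with $c$ and $C$ changed by fixed factors.

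In case 3 of that proposition, recentre the chart at $\Phi_\delta(p)$ and dilate it by a fixed multiple of $\sqrt{\mu(p)}\ge1$. We obtain constants $b,c,C$ *independent of $\varepsilon$* with the following properties.

* At each point of $\mathcal T$, the pair $(g_\delta,\varphi_\delta)$ is of type I$(b)$ or II$(b,c/\varepsilon)$.
* At the points coming from case 3, all eigenvalues of $L\varphi_\delta$ with respect to $g_\delta$ are at least $-C$, and the largest is at least $c/\varepsilon-C$.

Enlarge $b$ so that $b\ge C+2$ and so that metrics $C^2$-close to the Euclidean one are $b$-bounded. Let $\Lambda=\Lambda(n,b)$. Fix $\varepsilon$ so that $c/\varepsilon-C>\Lambda+1+nC$, and then fix $r_*$.

**Step 2: the limit outside $\Sigma$.** The formulas of §5 show that, as $\delta\to0$, the pair $\delta^{2\varepsilon}(g_\delta,\varphi_\delta)$ converges smoothly on compact subsets of $\mathcal T\setminus\Sigma$. The limit $(g_*,\varphi_*)$ is obtained through $\Phi$ from
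$$\varepsilon^2r^\varepsilon\Big(\omega+\sum\frac{|Dw_i|^2}{r_i+\kappa r}\Big),\qquad -\sum(r_i+\kappa r)^\varepsilon .$$
Each point of $\mathcal T\setminus\Sigma$ comes from case 3 when $\delta$ is small. So the eigenvalues of $L\varphi_*$ with respect to $g_*$ are at least $-C$, and the largest exceeds $\Lambda+1+nC$. In particular their sum is positive.

Extend $\varphi_*$ continuously by $0$ on $\Sigma$. Choose $e_0>0$ so small that the sets $\mathcal T_s=\{\varphi_*\ge-se_0\}$, for $0<s\le4$, are compact in the interior of $\mathcal T$. Put $\Omega=X\setminus\operatorname{int}\mathcal T_1$.

**Step 3: extending the function.** Choose a Hermitian metric on $X$ equal to $g_*$ near $\mathcal T_4\cap\Omega$, and let $\gamma$ be a Gauduchon metric conformal to it. The equation $\operatorname{tr}_\gamma Lu=h$ has a smooth solution whenever $\int_Xh\,dV_\gamma=0$ [Ga]. Take $h=1$ near $\Omega$, and make its integral zero by adjusting it inside $\mathcal T_{1/2}$. After multiplying $u$ by a small positive constant, we have $|u|<e_0/2$ on $X$ and $\operatorname{tr}_\gamma Lu>0$ near $\Omega$.

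Near $\Omega$, define $\hat\varphi$ to be a regularized maximum [De, I.5.18] of $\varphi_*$ and $u-3e_0$ on $\mathcal T_4$, and to be $u-3e_0$ outside $\mathcal T_4$. For a small regularization parameter, $\hat\varphi$ is smooth and equals $\varphi_*$ near $\mathcal T_2\cap\Omega$.

The regularized maximum is convex, with nonnegative partial derivatives that sum to $1$. Hence $\alpha=L\hat\varphi$ has positive $\gamma$-trace. In particular, $\alpha$ has a positive eigenvalue at every point near $\Omega$.

**Step 4: extending the metric.** Patch $g_*$ with a large multiple of $\gamma$. This gives a metric $g'$ near $\Omega$, equal to $g_*$ on $\mathcal T_2$, with $\alpha\ge-Cg'$. Let $H$ be the $g'$-selfadjoint endomorphism representing $\alpha$. Its largest eigenvalue is at least some $s_0>0$ on $\Omega$.

Choose a smooth $f:\mathbb R\to(0,1]$ with $f=1$ on $(-\infty,0]$ and $f\le s_0/(\Lambda+1)$ on $[s_0,\infty)$. Choose a smooth $\vartheta:X\to[0,1]$ equal to $0$ on $\mathcal T_{3/2}$ and to $1$ outside $\mathcal T_2$. Put
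$$\hat g=g'\big((1-\vartheta+\vartheta f(H))\,\cdot\,,\cdot\big).$$
This is a smooth metric, equal to $g_*$ on $\mathcal T_{3/2}$. Passing from $g'$ to $\hat g$ leaves the negative eigenvalues of $\alpha$ unchanged and does not decrease the positive ones. So on $\Omega$ all eigenvalues of $\alpha$ with respect to $\hat g$ are at least $-C$. The largest is at least $\Lambda+1$: on $\mathcal T_2$ by Step 2, and elsewhere by the choice of $f$.

**Step 5: gluing.** Use a fixed cutoff to form a pair on $X$ that equals $(g_\delta,\varphi_\delta)$ on $\mathcal T_{5/4}$ and $\delta^{-2\varepsilon}(\hat g,\hat\varphi)$ outside $\mathcal T_{3/2}$. After multiplication by $\delta^{2\varepsilon}$, this pair converges smoothly to $(\hat g,\hat\varphi)$ near $\Omega$.

At $p\in\Omega$, take coordinates in which $\hat g(p)$ is the identity and $\alpha(p)$ is diagonal, with the largest eigenvalue first. Dilate them by $\delta^{-\varepsilon}$. On the unit ball, the glued metric tends to the Euclidean metric in $C^2$, and the Hessian of the glued function tends to that diagonal form. The convergence is uniform in $p$. So for small $\delta$ the pair is of type II$(b,\Lambda)$ on $\Omega$.

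At points of $\mathcal T_1$, Step 1 applies. The type II charts found there have bounded $g_\delta$-diameter, so they lie in $\mathcal T_{5/4}$ for small $\delta$. Proposition 3.2 completes the proof. ∎

## 7. Proofs of the main results

**Proof of Theorem B.** Compose $f$ with a self-map of $\mathbb P^1$ of large degree, so that all summands of $f^*T_X$ have degree at least $a_0(n)$. Since $H^1(f^*T_X)=0$, the deformations of $f$ form a manifold with tangent space $H^0(f^*T_X)$, by Kodaira's theorem [Kod] applied to the graph. The degree bound persists under small deformations.

A general small deformation is an embedding, by the usual count (compare [Kol, II.3.14]). Indeed, $H^1(f^*T_X(-p-q))=0$ for all $p,q$. So identifying two given points, or having zero derivative at a given point, is a condition of codimension $n\ge3$, while the points vary in at most two dimensions.

The normal bundle of the embedded curve is a quotient of the restriction of $T_X$. Its summands therefore have degree at least $a_0(n)$, and Theorem 6.1 applies. ∎

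**Proof of Theorem A.** Let $X$ be projective and rationally connected. If $n\ge3$, there is a map $f:\mathbb P^1\to X$ with $f^*T_X$ ample [Kol, IV.3], and Theorem B applies. On $\mathbb P^1$ and $\mathbb P^2$ use the Fubini–Study metric.

Any other rational surface has a birational morphism onto a Hirzebruch surface. The latter has sections of arbitrarily large self-intersection that avoid any given finite set. Lift such a section to $X$ and apply Theorem 6.1.

Conversely, let $g$ have RBC $>0$ on a compact Kähler manifold $X$. At a point, consider the real bilinear form
$$R(A,A')=\sum R_{i\bar jk\bar l}A^{i\bar j}A'^{k\bar l}$$
on the compact convex set $\{A\ge0:g(A)=1\}$. It is positive on the diagonal, so $\min_{A'}\max_AR(A,A')>0$. By the minimax theorem, some $A$ satisfies $R(A,A')>0$ for all $A'$.

This condition on $A$ is open and convex. So we may take $A$ positive definite and, by a partition of unity, smooth on $X$. Then $(T_X,g)$ has positive mean curvature with respect to the Hermitian metric inverse to $A$. A compact Kähler manifold with this property is projective and rationally connected ([Y1, Corollary 1.5], [LZZ, Theorem 1.7]). ∎

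**Proof of Corollary C.** Fano manifolds are rationally connected, by Campana and Kollár–Miyaoka–Mori (see [Kol, V.2]). This gives part 1. In part 2, $Y$ is rationally connected [HW, Y1], and this property is a birational invariant.

For part 3, realize the group as the fundamental group of a closed oriented four-manifold. By Taubes [Ta], its connected sum with sufficiently many copies of $\overline{\mathbb{CP}}{}^2$ has an anti-self-dual metric. The twistor space of this metric is a compact complex threefold. It is an $S^2$-bundle over the four-manifold, so it has the given fundamental group. The fibres are rational curves with normal bundle $\mathcal O(1)^{\oplus2}$ [AHS], so Theorem B applies. ∎
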